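# Online optimization with general norms: a cube-root barrier and optimal bounds for symmetric norms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kesselheim, Molinaro and Singla asked whether online packing and covering admit competitive ratios polylogarithmic in the dimension $n$ for every monotone norm. We show that they do not: fractional packing, covering and load balancing can all require ratio $\Omega(n^{1/3})$. For their decoupling inequality and for vector-valued stochastic probing, we prove that $n^{1/3}$ is the exact order up to logarithms. We also prove that every symmetric norm is within a constant factor of an $O(\log n)$-supermodular norm, which gives optimal $O(\log n)$-competitive algorithms. Finally, we determine the optimal packing ratio of every individual norm up to a constant factor, given a target value.

## 1. Introduction

Throughout, $n\ge2$ and $\|\cdot\|$ is a *monotone* norm on $\mathbb R^n$: $\|x\|\le\|y\|$ whenever $|x_i|\le|y_i|$ for all $i$. Its dual is $\|\cdot\|_*$. It is *symmetric* if it is also invariant under permutations of the coordinates. Maxima and inequalities of vectors are coordinatewise.

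The norm is known in advance, and requests arrive online.

* **Load balancing.** Each job offers finitely many vectors in $\mathbb R^n_+$, and the algorithm picks one. The cost is the norm of the sum.
* **Covering.** Constraints $\langle a_t,x\rangle\ge1$ arrive, with $0\ne a_t\ge0$. The algorithm maintains a feasible, nondecreasing $x\ge0$ and pays $\|x\|$.
* **Packing.** Items arrive with value $c_t>0$ and size $0\ne a_t\ge 0$. The algorithm chooses $x_t\ge0$, keeps $\|\sum_t x_ta_t\|\le1$, and earns $\sum_t c_tx_t$. The *width* $\rho$ is the ratio between the largest and smallest positive values of $a_{ti}\|e_i\|/c_t$.

In *packing with a target*, the algorithm is also given $G>0$. It has ratio $c$ if it is always feasible and earns at least $G/c$ in expectation whenever $\mathrm{OPT}\ge G$.

Two adapted sequences $(V_t)$ and $(V'_t)$ are *tangent* if $V_t$ and $V'_t$ have the same conditional law given $\mathcal F_{t-1}$. All probability spaces for such sequences and for martingales are finite.

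### Previous results

**General norms.** Kesselheim, Molinaro and Singla [KMS24] call a norm *$p$-supermodular* if its $p$-th power is supermodular on $\mathbb R^n_+$, and show that such norms admit good online algorithms. They ask for $\mathrm{polylog}(n,T,\rho)$-competitive packing for all norms, where $T$ is the number of items. More broadly, they ask for packing and covering guarantees that depend on the dimension instead of the number of constraints (§1.4.2 and §1.5).

The standard upper bound is $O(\sqrt n)$. For a maximum of $m$ linear forms, load balancing and packing with a target also have ratio $O(\log m)$. Both bounds are recalled in Section 2.

The lower bounds I know for these norm problems are polylogarithmic. Stronger bounds exist for related *integral* problems: a polynomial bound for online independent set in a known graph [BFL96], and $\exp(\Omega(\sqrt{\log n}))$ for submodular-cost covering [HLMT26].

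**Decoupling and probing.** For $p$-supermodular norms and nonnegative tangent sequences, [KMS24] prove $\mathbb E\|\sum V'_t\|\le O(p)\,\mathbb E\|\sum V_t\|$. This bounds the adaptivity gap of stochastic probing. When each probe reveals a single independent coordinate, the gap for general norms is now known to be $\tilde\Theta(\log^2n)$ [LLZ25, RS26]. Those results do not cover general tangent sequences.

**Symmetric norms.** The main theorem of [KMS24] approximates a symmetric norm within a factor $O(\log n)$ by an $O(\log n)$-supermodular norm. The best known ratios are:

* $O(\log^2n)$ for load balancing [KMS23, KMS24, KMPS26];
* $O(\log n\log(n\rho))$ for packing [KMS24];
* $O(\log n\log d)$, nonconstructively, for set-cover constraints of sparsity $d\le n$ [KMPS26].

### New results

**Theorem 1 (polynomial barrier).** Let $k\ge2$ and $n\ge k^3$. There is a monotone norm on $\mathbb R^n$, a maximum of $2^k$ linear forms in $|x|$ with 0/1 coefficients, with the following property. Every randomized algorithm for load balancing, covering, or packing (even with a target) has ratio at least $k/12$.

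This holds for fractional algorithms and for instances with at most $2k^2$ requests. The jobs have unit size and at most two allowed machines, the constraints have the form $x_u+x_v\ge1$, and $\rho=1$.

So the question of [KMS24] has a negative answer. Moreover, for load balancing and packing with a target, the classical bound $O(\log m)$ is optimal for all $m\le 2^{n^{1/3}}$.

**Theorem 2 (sharp decoupling).** For every monotone norm and all tangent sequences in $\mathbb R^n_+$,
$$\mathbb E\Big\|\sum_tV'_t\Big\|\le O(n^{1/3}\log^{4/3}n)\;\mathbb E\Big\|\sum_tV_t\Big\|.$$
A factor $\Omega(n^{1/3})$ is necessary for some norms. The worst-case adaptivity gap of stochastic probing with independent $\mathbb R^n_+$-valued items is also $\tilde\Theta(n^{1/3})$.

In this probing problem, a policy probes a set from a downward-closed family and earns the norm of the sum of the probed vectors.

**Theorem 3 (symmetric norms).** For every symmetric norm there is an $O(\log n)$-supermodular norm $N$ with $\|x\|\le N(x)\le160\|x\|$. Load balancing, covering, and packing with a target have deterministic $O(\log n)$-competitive algorithms. Packing without a target has a randomized $O(\log(n\rho))$-competitive algorithm.

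The order $\log n$ is optimal already for $\ell_\infty$ (load balancing and packing) and $\ell_1$ (covering); see [ANR95, BN09] and Section 6.

The last theorem identifies which norms are good for packing. Define
$$H=\sup\ \mathbb E\big\|\max_tM_t\big\|_*,$$
where the supremum is over martingales $M_0,\dots,M_T$ in $\mathbb R^n_+$ with $\|M_T\|_*\le1$ always. Then $1\le H\le n$. This is a quantitative form of the Hardy–Littlewood property of Banach lattices [GMT93].

**Theorem 4 (characterization).** For every monotone norm, the optimal ratio for packing with a target lies in $[H/4,\,4H]$. Without a target, for every $\rho\ge n$, the optimal ratio on instances of width at most $\rho$ lies between $H-1$ and $O(H\log\rho)$.

Inequalities of this kind were shown to be sufficient for covering and load balancing in [KMPS26]. Theorem 4 shows that for packing they are necessary as well as sufficient.

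I do not close the gap between $n^{1/3}$ and $\sqrt n$ for the three online problems.

## 2. From supermodularity to algorithms

For $p>1$, call a monotone norm $N$ an *$(\alpha,p)$-approximation* of $\|\cdot\|$ if

* $\|x\|\le N(x)\le\alpha\|x\|$, and
* $\Psi=N^p/p$ has a continuous, nondecreasing gradient on $\mathbb R^n_+$.

The second condition implies that $N$ is $p$-supermodular. By subadditivity of $N$,
$$\langle\nabla\Psi(u),z\rangle\le N(u)^{p-1}N(z)\qquad(u,z\ge0).\tag{1}$$

The next proposition uses gradients as prices, as in [A+16, KMS24]. For covering we approximate the *dual* norm, which avoids the extra logarithm in [KMS24].

**Proposition 5.** An $(\alpha,p)$-approximation of $\|\cdot\|$ gives ratio $O(\alpha p)$ for load balancing and $\alpha p$ for packing with a target. An $(\alpha,p)$-approximation of $\|\cdot\|_*$ gives ratio $\alpha p$ for covering. All three algorithms are deterministic.

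*Proof.* **Load balancing.** Greedy is $O(p)$-competitive for a $p$-supermodular norm [KMS24, Theorem 1.2]. Run it on $N$.

**Packing.** Let $u$ be the current total size. Increase $x_t$ as long as $N(u)<1$ and $c_t>(G/\alpha)\langle a_t,\nabla\Psi(u)\rangle$. The algorithm is feasible and earns at least $(G/\alpha)\Psi(u)$.

Suppose that $N(u)<1$ at the end. Since the gradient is nondecreasing, $c_t\le(G/\alpha)\langle a_t,\nabla\Psi(u)\rangle$ for every $t$. Then (1) gives $\mathrm{OPT}\le G\,N(u)^{p-1}<G$. So if $\mathrm{OPT}\ge G$, the algorithm ends with $N(u)=1$ and earns at least $G/(\alpha p)$.

**Covering.** Start with $u=0$ and maintain $x=\nabla\Psi(u)$. When $a_t$ arrives, add $\theta_ta_t$ to $u$, where $\theta_t\ge0$ is minimal such that $\langle a_t,x\rangle\ge1$. Such a $\theta_t$ exists because $\Psi$ grows superlinearly, and $x$ never decreases.

The step increases $\Psi$ by at most $\theta_t$. For an optimal solution $x^*$, it follows that
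$$N(u)^p/p\le\sum_t\theta_t\le\langle u,x^*\rangle\le N(u)\,\mathrm{OPT}.$$
By (1) and duality, $\|x\|\le\alpha N(u)^{p-1}\le\alpha p\,\mathrm{OPT}$. ∎

The John ellipsoid of a monotone norm is axis-parallel, so it gives a $(\sqrt n,2)$-approximation. A maximum of $m$ nonnegative linear forms is $(2,p)$-approximated by their $\ell_p$ norm, with $p=\max\{2,\log_2m\}$. These are the standard bounds quoted above.

**Removing the target.** Let $\kappa$ be the least positive value of $a_{ti}\|e_i\|/c_t$, and put $r=c_1/\|a_1\|$. Since $c_t\le\sum_ia_{ti}\|e_i\|/\kappa$, we have $\mathrm{OPT}\le n/\kappa$. Also $1/r\le n\rho\kappa$. Hence $r\le\mathrm{OPT}\le n^2\rho r$. Choosing a random target $2^jr$ in this range loses a factor $O(\log(n\rho))$.

## 3. Lower bounds

We use a random tree code [Sch96] in which the edges leaving one path overlap little with any other path. Rubinstein and Singla [RS26] used such a property for their polylogarithmic probing bound. Here each edge carries a whole block of coordinates, so that one hidden symbol governs many coordinates at once.

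Fix $k,q\ge2$ and put $\ell=k\lceil\log_2q\rceil$. For each string $\pi$ over $[q]$ with $1\le|\pi|\le k$ and each $r\in[\ell]$, we will choose a value $h(\pi,r)\in[k]$. Define the coordinate
$$P(\pi,r)=(|\pi|,\,r,\,h(\pi,r))\in[k]\times[\ell]\times[k].$$
For $\omega,b\in[q]^k$, let $z(\omega,b)$ be the indicator vector of the $k\ell$ distinct coordinates $P(\omega_{<t}b_t,r)$, with $t\in[k]$ and $r\in[\ell]$. Define
$$\|x\|=\max_{\omega\in[q]^k}\langle z(\omega,\omega),|x|\rangle .$$
Coordinates not of the form $P(\pi,r)$, including any added to reach dimension $n$, get coefficient 1 in every form. They are never used below. This gives a monotone norm with $\|e_i\|=1$ for all $i$.

**Lemma 6.** One can choose $h$ so that, for all $\omega$ and $b$,
$$\|z(\omega,b)\|\le\ell\,\big(6+|\{t:b_t=\omega_t\}|\big).$$

*Proof.* Choose the values of $h$ independently and uniformly. Fix $\omega,b,\omega'$. Call $(t,r)$ a *collision* if the strings $\omega_{<t}b_t$ and $\omega'_{\le t}$ differ but have the same value $h(\cdot,r)$.

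There are at most $k\ell$ possible collisions. They are independent, and each has probability $1/k$. So the probability of at least $5\ell$ collisions is at most
$$\binom{k\ell}{5\ell}k^{-5\ell}\le(e/5)^{5\ell}<8^{-\ell}.$$
There are $q^{3k}\le8^\ell$ triples $(\omega,b,\omega')$. Hence some $h$ has fewer than $5\ell$ collisions for every triple.

The inner product $\langle z(\omega,b),z(\omega',\omega')\rangle$ equals the number of collisions, plus $\ell$ for each $t$ with $\omega_{<t}b_t=\omega'_{\le t}$. For such a $t$, either $b_t=\omega_t$, or $t$ is the first position where $\omega$ and $\omega'$ differ. ∎

**Proof of Theorem 1.** Take $q=2$, so that $\ell=k$ and the dimension is $k^3$. Draw $\omega\in\{1,2\}^k$ uniformly, and let $\bar\omega$ be its complement. By Lemma 6, the vector $z^*=z(\omega,\bar\omega)$ has norm at most $6k$.

In round $t=1,\dots,k$, for each $r\in[k]$, put $u=P(\omega_{<t}1,r)$ and $v=P(\omega_{<t}2,r)$. Present:

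* for load balancing, a unit job allowed on machines $u$ and $v$;
* for covering, the constraint $x_u+x_v\ge1$;
* for packing, two items of value 1, with sizes $e_u$ and $e_v$.

The algorithm's decisions through round $t$ are independent of $\omega_t$. Given those decisions, the coordinate $P(\omega_{\le t},r)$ is a uniform choice between $u$ and $v$.

In load balancing and covering, each of these $k^2$ coordinates therefore has expected final value at least $1/2$. Their sum is one of the forms defining the norm, so the expected cost is at least $k^2/2$. The vector $z^*$ is a feasible integral solution of cost at most $6k$.

In packing, the expected total load on these coordinates is at least half the expected earnings. This load is at most 1, so the expected earnings are at most 2. The load $z^*/(6k)$ is feasible and earns $k/6$, which may be given to the algorithm as its target.

In each case the ratio is at least $k/12$. ∎

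**The lower bounds in Theorem 2.** Let $B(\pi)$ be the indicator vector of $\{P(\pi,r):r\in[\ell]\}$. With $q=2$, the sequences $V'_t=B(\omega_{\le t})$ and $V_t=B(\omega_{<t}\bar\omega_t)$ are tangent. Their sums have norms $k^2$ and at most $6k$, respectively.

For probing, take $q=k$, so the dimension is $k^3\lceil\log_2k\rceil$. The items are the strings $\pi$ of length less than $k$. Item $\pi$ has value $B(\pi b)$ for an independent uniform $b\in[k]$. A set of items is feasible if they are all prefixes of one string.

An adaptive policy follows the revealed symbols and earns $k\ell$. A nonadaptive policy fixes a path $\omega$ and earns at most $\mathbb E_b\|z(\omega,b)\|\le7\ell$. The gap is at least $k/7=\Omega((n/\log n)^{1/3})$. ∎

## 4. The decoupling upper bound

Rescale the coordinates so that $\|e_i\|=1$. Then $\|x\|_\infty\le\|x\|\le\|x\|_1$. Discard outcomes of probability zero.

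In Steps 1–3 we assume that $\|\sum_tV_t\|\le1$ always. By tangency, $\|V'_t\|\le1$ always. Put $Y=\max_tV'_t$, so that $0\le Y_i\le1$.

A *label* is a pair $(i,\beta)$ with $i\in[n]$ and $\beta\in\{2^{-j}:0\le j\le\lceil\log_2n\rceil\}$. Let $Q=O(n\log n)$ be the number of labels. A vector $x$ *hits* $(i,\beta)$ if $x_i\ge\beta$.

### Step 1: from sums to maxima

For a label $(i,\beta)$, put $X_t=\beta^{-1}V_{ti}\mathbf 1[V_{ti}\le\beta]$, and define $X'_t$ in the same way from $V'_t$. Both lie in $[0,1]$, so
$$e^{(X'_t-2X_t)/5}\le\tfrac12\big(e^{2X'_t/5}+e^{-4X_t/5}\big)\le1+\tfrac14(X'_t-X_t).$$
By tangency, $\mathbb E\exp\big(\sum_t(X'_t-2X_t)/5\big)\le1$. Let $\Delta$ be the maximum over all labels of $\big(\sum_t(X'_t-2X_t)\big)_+$. Then $\Pr[\Delta>a]\le Qe^{-a/5}$ for $a\ge0$.

For each $i$, use the least level $\beta\ge Y_i$, which satisfies $\beta\le2Y_i+1/n$. This gives $\sum_tV'_{ti}\le2\sum_tV_{ti}+\Delta(2Y_i+1/n)$, and therefore
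$$\Big\|\sum_tV'_t\Big\|\le2+\Delta(2\|Y\|+1).$$
For $a=5\ln(nQ)$ we have $\mathbb E(\Delta-a)_+\le5/n$. Since $\|Y\|\le n$, we conclude that
$$\mathbb E\Big\|\sum_tV'_t\Big\|\le O(\log n)\,(1+\mathbb E\|Y\|).\tag{2}$$

### Step 2: light coordinates

For each outcome, choose $s\ge0$ with $\|s\|_*\le1$ and $\langle s,Y\rangle=\|Y\|$. Put $w=n^{-1/3}\ln^{2/3}n$, which is at least $1/n$. Call $i$ *light* if $s_iY_i\le w$, and *heavy* otherwise.

Two applications of Cauchy–Schwarz give
$$\mathbb E\sum_{i\text{ light}}s_iY_i\le\sum_i\mathbb E\sqrt{ws_iY_i}\le\sqrt{nw\,\langle\mathbb Es,\mathbb EY\rangle}\le\sqrt{nw}.\tag{3}$$
The last step uses $\|\mathbb EY\|\le\|\mathbb E\sum_tV'_t\|=\|\mathbb E\sum_tV_t\|\le1$.

### Step 3: heavy coordinates

We take a union bound over short lists of labels, in the spirit of [Rub16, LLZ25].

Call a set $I$ of labels *alive at time $t$* if, for some outcome in the current atom of $\mathcal F_t$, every label of $I$ is hit by one of $V_{t+1},\dots,V_T$. Subsets of alive sets are alive. A set alive at $t$ is alive at $t-1$. Only the empty set is alive at $T$.

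Consider the outcomes in the current atom of $\mathcal F_{t-1}$ for which $I$ is alive at time $t$. Let $Z_t(I)$ be the set of labels that $V_t$ hits in at least one of these outcomes. This set is $\mathcal F_{t-1}$-measurable, and it has two properties:

* **(a)** If $\lambda\in Z_t(I)$, then $I\cup\{\lambda\}$ is alive at $t-1$.
* **(b)** If $V_t$ hits a label outside $Z_t(I)$, then $I$ is not alive at $t$.

**A fixed list.** Fix a deterministic list of $r$ distinct labels. Let $I_t$ be its longest prefix that is alive at $t$. Call $t$ a *drop* if $I_t\ne I_{t-1}$. Call $t$ a *surprise* if it is not a drop and $V'_t$ hits a label outside $Z_t(I_{t-1})$. By tangency and (b),
$$\Pr[t\text{ is a surprise}\mid\mathcal F_{t-1}]\le\Pr[t\text{ is a drop}\mid\mathcal F_{t-1}].$$
Hence $(3/2)^{\#\text{surprises}}\,(1/2)^{\#\text{drops}}$ is a supermartingale. There are at most $r$ drops, so $\mathbb E(3/2)^{\#\text{surprises}}\le2^r$.

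Put $K=\lfloor2/w\rfloor$. Let $R$ be the largest number of surprises of any list of length at most $K$. Summing over lists gives $\mathbb E(3/2)^R\le(2Q+1)^K$. By Jensen's inequality,
$$\mathbb ER=O(K\log n).\tag{4}$$

**A list for each outcome.** Now fix an outcome. Each heavy $i$ has $Y_i>w\ge1/n$. Give it the label $(i,\beta)$ with $\beta\le Y_i<2\beta$, so that $s_i\beta>w/2$. Let $S$ be the set of these labels.

For each heavy $i$, *mark* one time $t$ with $V'_{ti}=Y_i$. Since $\langle s,V'_t\rangle\le1$, the sum $\sum_{i\text{ heavy}}s_iY_i$ is at most the number of marked times.

Build a list backward in time. Start with $I_T=\emptyset$. Given $I_t$, extend it to a maximal subset $I_{t-1}$ of $S$ that is alive at $t-1$. List the labels of $I_0$ in order of insertion. By maximality, $I_t$ is the longest prefix of this list that is alive at $t$, so the notation agrees with that above.

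The list is short. Since $I_0$ is alive at time 0, there is an outcome $\omega'$ in which the vectors $V_t$ hit all its labels. These labels have distinct coordinates, so
$$|I_0|\,w/2\le\Big\langle s,\sum_tV_t(\omega')\Big\rangle\le1 .$$
Thus $|I_0|\le K$.

To each marked time $t$, assign the label $\lambda_t$ of one coordinate that marked it. These labels are distinct. So at most $K$ marked times have $\lambda_t\in I_0$, and at most $K$ are drops.

Let $t$ be any other marked time. By maximality, $I_{t-1}\cup\{\lambda_t\}$ is not alive at $t-1$. By (a), $\lambda_t\notin Z_t(I_{t-1})$. Since $V'_t$ hits $\lambda_t$, the time $t$ is a surprise. There are therefore at most $2K+R$ marked times.

Together with (3) and (4), this gives
$$\mathbb E\|Y\|\le\sqrt{nw}+O(w^{-1}\log n)=O\big((n\log n)^{1/3}\big).$$
By (2), $\mathbb E\|\sum_tV'_t\|\le C_0$ for some $C_0=O(n^{1/3}\log^{4/3}n)$.

### Step 4: removing the boundedness assumption

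Put $U_t=\|V_1+\dots+V_t\|$. Call a vector *big at time $t$* if its norm exceeds $2U_{t-1}$. The norms of successive big $V_t$ at least double, so they sum to at most $2U_T$. By tangency, the big $V'_t$ have expected total norm at most $2\,\mathbb EU_T$.

For $j\in\mathbb Z$, modify both sequences by keeping a vector only if it is not big and $2^j\le U_{t-1}<2^{j+1}$. Replace every other vector by zero. The modified sequences are tangent. The kept $V_t$ have a sum of norm at most $6\cdot2^j$. Nothing is kept until $U$ has reached $2^j$.

Apply the bounded case conditionally at that stopping time. The sum of the kept $V'_t$ then has expected norm at most $6C_02^j\Pr[U_T\ge2^j]$. Every nonzero vector that is not big is kept for exactly one $j$. Summing over $j$ gives
$$\mathbb E\Big\|\sum_tV'_t\Big\|\le(12C_0+2)\,\mathbb EU_T.$$

For probing we use the reduction of [KMS24]. Let $V'_t$ be the value of the $t$-th item probed by an optimal adaptive policy, or zero once the policy has stopped. Let $V_t$ be the value of the same item in an independent copy of the instance. These sequences are tangent, and $\mathbb E\|\sum_tV_t\|$ is the value of a randomized nonadaptive policy. This completes the proof of Theorem 2. ∎

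## 5. Symmetric norms

For $x\ge0$, let $A_k(x)$ be the average of its $k$ largest coordinates. Then $A_k$ is nonincreasing in $k$, and $kA_k$ is nondecreasing in $k$. We also use two elementary facts:
$$A_k(x)\le t+\frac1k\sum_i(x_i-t)_+\ \text{ for all }t,\qquad \frac1k\sum_i(x_i-t)_+\le A_k(x)\ \text{ for }t\ge A_k(x).\tag{5}$$

### 5.1 Reduction to polynomially many norms

Put $J=\lceil\log_4n\rceil$. A *profile* $\mathbf k$ is a sequence $n\ge k_1\ge\dots\ge k_J\ge1$ of powers of two. Set $k_0=k_{-1}=n$, and define
$$F_{\mathbf k}=\sum_{j=0}^J4^{-j}A_{k_j}.$$
There are $\binom{J+\lfloor\log_2n\rfloor}{J}\le2n^{3/2}$ profiles. Let $\mu_{\mathbf k}$ be the largest number with $\mu_{\mathbf k}F_{\mathbf k}\le\|\cdot\|$. The next lemma is a variant of the reduction to ordered norms in [CS19].

**Lemma 7.** For a symmetric norm, $\|x\|\le8\max_{\mathbf k}\mu_{\mathbf k}F_{\mathbf k}(x)$.

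*Proof.* Fix $x\ge0$, and write $u^\downarrow$ for the decreasing rearrangement of $u$. By duality and symmetry, there is a nonincreasing $w\ge0$ with $\|w\|_*=1$ and $\langle w,x^\downarrow\rangle=\|x\|$. It satisfies $\langle w,u^\downarrow\rangle\le\|u\|$ for all $u\ge0$.

Summation by parts writes $f(u)=\langle w,u^\downarrow\rangle/\|w\|_1$ as a convex combination of the $A_k(u)$. Thus $f=\int_0^1A_{K(\theta)}\,d\theta$ for a nondecreasing function $K:(0,1]\to[n]$. For $1\le j\le J$, let $k_j$ be $K(4^{-j})$ rounded down to a power of two.

On $(4^{-j},4^{-j+1}]$ the integrand is at most $A_{k_j}$. The interval $(0,4^{-J}]$ contributes at most $A_1/n\le A_n$. So $f\le3F_{\mathbf k}$.

For $0\le j\le J$, the integrand on $(4^{-j-1},4^{-j}]$ is at least $A_{k_j}/2$. So $f\ge\frac38F_{\mathbf k}$, which gives $\mu_{\mathbf k}\ge\frac38\|w\|_1$. Hence $\|x\|\le3\|w\|_1F_{\mathbf k}(x)\le8\mu_{\mathbf k}F_{\mathbf k}(x)$. ∎

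### 5.2 Approximating one profile

**Lemma 8.** For each $F=F_{\mathbf k}$ there is a monotone norm $N$ with $F/5\le N\le2F$ such that $N^p$ has a continuous, nondecreasing gradient on $\mathbb R^n_+$ for every $p\ge1+132(J+\ln n)$.

We replace each term of $F$ by a smooth threshold. The thresholds are separated, so a coordinate that is crossing one threshold is already fully counted by the previous one. This lets level $j$ be smoothed at cost $O(1+\log(k_{j-2}/k_j))$, and these costs telescope.

*Proof.* **Construction.** For $1\le j\le J$, define
$$\eta_j=\frac{k_j}{k_{j-2}},\qquad r_j=2+\ln\frac1{\eta_j},\qquad L=\sum_{j=1}^Jr_j,\qquad\varepsilon_j=\frac{4^j}L,\qquad\delta_j=r_j\varepsilon_j.$$
Then $L\le2J+2\ln n$ and $\sum_j4^{-j}\delta_j=1$.

Convolve the function $s\mapsto\min\{1,\eta_j(e^s-1)_+\}$ with a smooth probability density supported in $[0,1]$. The result $\chi_j$ equals 0 on $(-\infty,0]$, equals 1 on $[r_j,\infty)$, and satisfies $0\le\chi_j'\le\chi_j+\eta_j$.

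Put $g_j(s)=\int_{-\infty}^s\chi_j(u/\varepsilon_j)\,du$. Then $g'_j=0$ on $(-\infty,0]$, $g'_j=1$ on $[\delta_j,\infty)$, and
$$(s-\delta_j)_+\le g_j(s)\le s_+,\qquad0\le g''_j\le(g'_j+\eta_j)/\varepsilon_j.\tag{6}$$

Set $\tau_0=\sigma_0=\frac1n\sum_ix_i$. For $j\ge1$, define $\tau_j(x)$ and $\sigma_j(x)$ by
$$\tau_j=2\sigma_{j-1}+\frac1{k_j}\sum_ig_j(x_i-\tau_j),\qquad\sigma_j=\tau_j+\delta_j.\tag{7}$$
Write $g'_{ji}=g_j'(x_i-\tau_j)$, and define $g''_{ji}$ likewise. In the first equation of (7), the left side minus the right side has $\tau_j$-derivative
$$D_j=1+\frac1{k_j}\sum_ig'_{ji}\ge1.$$
So $\tau_j$ is uniquely defined and smooth on $\mathbb R^n$. Put
$$\Phi=\sum_{j=0}^J4^{-j}\tau_j,\qquad\text{so that}\qquad\sum_{j=0}^J4^{-j}\sigma_j=\Phi+1.$$
From now on $x\ge0$, so all thresholds are nonnegative.

**Values.** By (5)–(7), we have $\tau_j\le2\sigma_{j-1}+A_{k_j}$ and $A_{k_j}\le\sigma_j+\tau_j$. Multiply by $4^{-j}$ and sum, using $\tau_0=A_n$. This gives $\Phi\le F+\frac12(\Phi+1)$ and $F\le2\Phi+1$. Thus
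$$\Phi\le2F+1,\qquad F\le2\Phi+1.\tag{8}$$

**Few coordinates exceed a threshold.** We claim that
$$|\{i:x_i>\tau_j\}|\le k_{j-1},\qquad\text{and hence}\qquad k_jD_j\le2k_{j-1}.\tag{9}$$
This is trivial for $j=1$. For $j\ge2$, if $x_i>\tau_j\ge2\sigma_{j-1}$, then
$$g_{j-1}(x_i-\tau_{j-1})\ge x_i-\sigma_{j-1}>\sigma_{j-1}.$$
By (7), the values $g_{j-1}(x_i-\tau_{j-1})$ sum to at most $k_{j-1}\sigma_{j-1}$. The claim follows.

**Derivatives.** Put $v_j=\nabla\tau_j$. Differentiating (7) gives
$$D_jv_j=2v_{j-1}+\frac1{k_j}\sum_ig'_{ji}e_i,$$
$$D_j\nabla^2\tau_j=2\nabla^2\tau_{j-1}+\frac1{k_j}\sum_ig''_{ji}(e_i-v_j)(e_i-v_j)^{\mathsf T}.$$
By induction, each $\tau_j$ is nondecreasing and convex, and so is $\Phi$.

Define $\lambda_{J+1}=0$ and $\lambda_j=(4^{-j}+2\lambda_{j+1})/D_j$. Downward induction gives
$$4^{-j}\le\lambda_jD_j\le2\cdot4^{-j}.\tag{10}$$
Multiply the two recursions by $\lambda_j$ and sum over $j\ge1$. With $y=\nabla\Phi=\sum_j4^{-j}v_j$ and $h_{ji}=\lambda_jg''_{ji}/k_j\ge0$, we obtain
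$$y_i=\frac{1+2\lambda_1}n+\sum_{j\ge1}\frac{\lambda_jg'_{ji}}{k_j},\qquad\nabla^2\Phi=\sum_{j\ge1}\sum_ih_{ji}(e_i-v_j)(e_i-v_j)^{\mathsf T}.\tag{11}$$

**The key estimates** are
$$h_{ji}\le L\,4^{-j}y_i,\qquad\sum_ih_{ji}\le2L\,16^{-j}.\tag{12}$$
For the first, we may assume $x_i>\tau_j$, since otherwise $h_{ji}=0$. By (6) and (10),
$$\varepsilon_jh_{ji}\le\frac{\lambda_jg'_{ji}}{k_j}+\frac{2\cdot4^{-j}}{k_{j-2}}.$$
The first summand is term $j$ of $y_i$ in (11). We show that the second is at most the preceding term. For $j=1$ it equals $1/(2n)$. For $j\ge2$ we have $g'_{j-1,i}=1$, so by (9) and (10) the preceding term is
$$\frac{\lambda_{j-1}}{k_{j-1}}\ge\frac{4^{-(j-1)}}{k_{j-1}D_{j-1}}\ge\frac{2\cdot4^{-j}}{k_{j-2}}.$$
Thus $\varepsilon_jh_{ji}\le y_i$. For the second estimate, (6), (9) and (10) give
$$\varepsilon_j\sum_ih_{ji}\le\lambda_j\Big(D_j-1+\frac{k_{j-1}}{k_{j-2}}\Big)\le\lambda_jD_j\le2\cdot4^{-j}.$$

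**The Hessian of $\Phi$.** By (11), its entries are
$$\Phi_{il}=\mathbf 1[i=l]\sum_jh_{ji}-\sum_j(h_{ji}v_{jl}+h_{jl}v_{ji})+\sum_j\Big(\sum_ah_{ja}\Big)v_{ji}v_{jl}.$$
Using (12) and $y=\sum_j4^{-j}v_j$, we get
$$-2L\,y_iy_l\le\Phi_{il}\le\mathbf 1[i=l]\sum_jh_{ji}+2L\,y_iy_l.\tag{13}$$
If $h_{ji}\ne0$, then $x_i<\sigma_j$. Hence $x_i\sum_jh_{ji}\le Ly_i(\Phi+1)$. With $\gamma=\langle y,x\rangle$, this gives
$$(\nabla^2\Phi\,x)_i\le L(\Phi+1+2\gamma)\,y_i.\tag{14}$$

**The norm.** Let $N$ be the monotone norm whose unit ball is $\{x:\Phi(|x|)\le2\}$. Take $x\ge0$ with $N(x)=1$, so that $\Phi(x)=2$. By (8), $\frac12\le F(x)\le5$. Hence $F/5\le N\le2F$.

Convexity and (8) give $\gamma\ge\Phi(x)-\Phi(0)\ge1$. They also give $2+(t-1)\gamma\le\Phi(tx)\le2tF(x)+1$. Letting $t\to\infty$ shows that $\gamma\le10$.

By the implicit function theorem, $N$ is smooth on $\mathbb R^n_+\setminus\{0\}$. Differentiate the identity $\Phi(x/N(x))=2$, as [KMS24] do for Orlicz norms. At our point $x$ this gives
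$$\nu:=\nabla N=y/\gamma,\qquad\nabla^2N=\gamma^{-1}(I-\nu x^{\mathsf T})\,\nabla^2\Phi\,(I-x\nu^{\mathsf T}).$$
Expand the product, and use (13), (14) and $x^{\mathsf T}\nabla^2\Phi\,x\ge0$. We find
$$N_{il}\ge-\big(2\gamma+2(3+2\gamma)\big)L\,\nu_i\nu_l\ge-66L\,\nu_i\nu_l.$$
Thus $(N^p)_{il}=p\big(N_{il}+(p-1)\nu_i\nu_l\big)\ge0$ whenever $p\ge1+66L$. By homogeneity, this holds at every nonzero $x\ge0$. The gradient of $N^p$ is nonnegative and tends to zero at the origin, so it is continuous and nondecreasing on $\mathbb R^n_+$. ∎

### 5.3 Proof of Theorem 3

Let $p=1+132(J+\ln n)$, and let $N_{\mathbf k}$ be the norms from Lemma 8. Define
$$N=40\Big(\sum_{\mathbf k}(\mu_{\mathbf k}N_{\mathbf k})^p\Big)^{1/p}.$$
This is a monotone norm, and $N^p$ has a continuous, nondecreasing gradient. Lemmas 7 and 8 give $N\ge\|\cdot\|$. There are at most $2^p$ profiles, so $N\le40\cdot2\cdot2\,\|\cdot\|=160\|\cdot\|$.

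The dual of a symmetric norm is symmetric, so it has such an approximation too. The algorithms now follow from Section 2. ∎

The construction is explicit. Each $\mu_{\mathbf k}$ takes one evaluation of the dual norm, and the thresholds and the norms $N_{\mathbf k}$ are evaluated by one-dimensional root finding.

## 6. The packing ratio of an individual norm

This section proves Theorem 4. Rescale so that $\|e_i\|=1$, which does not change $H$.

**Lower bounds.** Take a martingale as in the definition of $H$ such that $W=\|\max_tM_t\|_*$ satisfies $\mathbb EW\ge H-\epsilon$. In round $t$, for each $i$ with $M_{ti}>0$, present an item of size $e_i$ and value $M_{ti}$. By duality, $\mathrm{OPT}=W$.

Suppose an online algorithm buys the vector $u_t$ in round $t$. By the martingale property, its expected earnings are
$$\mathbb E\sum_t\langle u_t,M_t\rangle=\mathbb E\Big\langle\sum_tu_t,M_T\Big\rangle\le1.\tag{15}$$

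Let $\tau$ be the first time that $\|\max_{u\le t}M_u\|_*\ge H/2$, with $\tau=\infty$ if there is none. Split the maximum at $\tau$, and apply the definition of $H$ conditionally to the martingale from time $\tau$ onward. This gives
$$\mathbb EW\le H/2+H\Pr[\tau<\infty].$$
Hence $\Pr[W\ge H/2]\ge\frac12-\epsilon/H$. An algorithm with ratio $c$ and target $H/2$ therefore earns at least $(H/4-\epsilon/2)/c$ in expectation. By (15), letting $\epsilon\to0$ gives $c\ge H/4$.

For the problem without a target, omit all items of value below $1/n$. All values are at most 1, so the width is now at most $n$. The optimum is at least $W-1$, and (15) still holds. So the ratio is at least $H-1$.

**Upper bounds.** We use posterior matching and minimax, following [KMPS26]. Scale the values so that $G=1$.

First fix a finitely supported distribution on instances with $\mathrm{OPT}\ge1$. For each instance, choose a feasible $x^*$ of value exactly 1. Pad the instances to a common length $T$ with empty requests. Let $\mathcal F_t$ be generated by the first $t$ requests, and put $\xi_t=\mathbb E[x^*_t\mid\mathcal F_t]$. Then $\mathbb E\sum_tc_t\xi_t=1$.

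Choose $s\ge0$ with $\|s\|_*\le1$ and $\langle s,\sum_t\xi_ta_t\rangle=\|\sum_t\xi_ta_t\|$. Put $M_t=\mathbb E[s\mid\mathcal F_t]$. Then
$$\mathbb E\Big\|\sum_t\xi_ta_t\Big\|=\mathbb E\sum_t\xi_t\langle a_t,M_t\rangle=\mathbb E\sum_tx^*_t\langle a_t,M_t\rangle\le\mathbb E\big\|\max_tM_t\big\|_*\le H.$$

Let $\tau$ be the first time that $\|\sum_{u\le t}\xi_ua_u\|>2H$. By Markov's inequality, $\Pr[\tau<\infty]\le\frac12$. Play $\xi_t/(2H)$ before time $\tau$, and play zero from $\tau$ onward. This is always feasible. Since $\{\tau\le t\}\in\mathcal F_t$,
$$\mathbb E\sum_{t\ge\tau}c_t\xi_t=\mathbb E\sum_{t\ge\tau}c_tx^*_t\le\Pr[\tau<\infty]\le\tfrac12.$$
So the expected earnings are at least $1/(4H)$.

It remains to remove the distribution. A deterministic algorithm assigns a number in $[0,1/\|a_t\|]$ to each sequence of $t$ items. The feasible algorithms form a convex set that is compact in the product topology. The earnings on each instance are a continuous linear function on this set.

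By the minimax theorem, for each finite set of instances with $\mathrm{OPT}\ge1$, one algorithm earns at least $1/(4H)$ on all of them. By compactness, one algorithm does so on all such instances. Guessing the target as in Section 2 gives the bound $O(H\log\rho)$. ∎

**Example.** Take $\ell_\infty$ with $n=2^d$. Let $M_t$ be the posterior distribution of a uniformly random coordinate after its first $t$ bits are revealed. Then $\|\max_tM_t\|_1=1+d/2$. So the ratio $O(\log n)$ in Theorem 3 is optimal even with a target.

## 7. What remains open

For general norms, the optimal ratios of the three online problems (with a target, for packing) lie between $\Omega(n^{1/3})$ and $O(\sqrt n)$. I conjecture that the exponent is $1/3$. By Theorem 4, the packing case is equivalent to the bound $H\le n^{1/3+o(1)}$ for all monotone norms.

Theorem 2 gives evidence for the conjecture. Suppose a load-balancing instance is drawn from a known finite distribution, and a reference solution's assignment of each batch of jobs is disclosed just after the algorithm places that batch. Sampling each assignment from its posterior produces a tangent sequence. Its expected cost is therefore $\tilde O(n^{1/3})$ times that of the reference solution. The instances of Theorem 1 remain hard under this disclosure, so in that setting the exponent $1/3$ is exact.
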